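# The optimal rate of strong convergence for random permutations and Haar matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the norm of any fixed matrix-valued polynomial in independent random permutation matrices exceeds its free limit by at most $N^{-2/3+\varepsilon}$, with high probability. The exponent is optimal. The same bound holds for Haar orthogonal and unitary matrices. The best previous exponents were $1/6$ for permutations and $1/2$ for Haar matrices.

## 1. Introduction

Let $\mathbf F_r$ be the free group on $s_1,\dots,s_r$, and let $\lambda$ be its regular representation. Let $\pi_N$ send the generators to independent matrices of one of three kinds:

- uniform $N\times N$ permutation matrices, restricted to $\mathbf 1^\perp$;
- Haar orthogonal matrices;
- Haar unitary matrices.

For uniform notation, the Haar matrices also have dimension $N-1$. *Strong convergence* means that $\|\pi_N(P)\|\to\|\lambda(P)\|$ for every $P\in M_m(\mathbb C[\mathbf F_r])$. It is due to Collins and Male [CM] for Haar matrices and to Bordenave and Collins [BC] for permutations.

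**Previous results.** The following upper bounds on $\|\pi_N(P)\|-\|\lambda(P)\|$ were known.

- For permutations, Chen, Garza-Vargas, Tropp and van Handel [CGTV] proved the rate $(\log N/N)^{1/8}$. Chen, Garza-Vargas and van Handel [CGV] improved it to $(\log N/N)^{1/6}$.
- For Haar matrices the best rate was $N^{-1/2+o(1)}$ (Parraud [Pa]; [CGV]). The rate $N^{-2/3}$ for arbitrary $P$ is predicted in [CGV, §1.3.2].
- Huang, McKenzie and Yau [HMY] obtained the rate $N^{-2/3}$, with Tracy–Widom fluctuations, for the adjacency matrix of a random regular graph. It was unclear whether such methods could treat general polynomials [CGTV, §3.2.1].

Recently, Huang and Xu [HX] proved a local law, away from singular energies, for random lifts of simple graphs of minimum degree at least three.

**Theorem 1.** Fix $P\in M_m(\mathbb C[\mathbf F_r])$ and $\varepsilon>0$. There is $c>0$ such that, in all three models and for all large $N$,
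$$\mathbb P\big(\|\pi_N(P)\|\le\|\lambda(P)\|+N^{-2/3+\varepsilon}\big)\ge1-N^{-c}.$$

No assumption is made on $P$ or on its spectral edges.

**Corollary 2.** If $P$ is self-adjoint, then with probability at least $1-N^{-c}$ every eigenvalue of $\pi_N(P)$ is within $N^{-2/3+\varepsilon}$ of the spectrum of $\lambda(P)$. In particular, every new eigenvalue of a random $N$-lift of any fixed connected finite multigraph is this close to the spectrum of its universal cover.

*Proof.* The spectrum of $\lambda(P)$ has finitely many gaps, because projections in $M_m(C^*_{\rm red}\mathbf F_r)$ have integer trace [PV]. Apply Theorem 1 to $K\pm P$ and $K-(P-x)^2$, where $K$ is large and $x$ runs over the midpoints of the gaps. The adjacency matrix of a lift is a polynomial with one generator for each base edge. ∎

**Optimality.** Take $r\ge2$ and $P=\sum(s_i+s_i^{-1})$. The permutation model is a simple graph with probability bounded below, and is then contiguous to the uniform $2r$-regular graph [GJKW]. By the Tracy–Widom limit in [HMY], the excess is larger than $N^{-2/3}$ with probability bounded below. So the exponent cannot be improved for permutations.

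**Method.** Like Huang and Yau [HY, §6], we compare with the infinite tree. In their argument, switching edges between two infinite trees produces two infinite trees. Hence the tree Green function satisfies the switching expansion exactly, and the expansion cancels to all orders without being computed.

A similar cancellation appears here dynamically. We start from disjoint trees and build the random graph by switchings, so that the deviation from the tree Green function is almost a martingale. A convexity argument first reduces every $P$ to a nondegenerate square-root edge.

Attaching trees to free half-edges comes from [BHY], and the martingale viewpoint from the method of characteristics [SW, AH]. To my knowledge, a related edge-by-edge construction underlies the deterministic algorithm for regular Ramanujan graphs in [O]. The certificates in Section 2 are a variant of Lehner's formula [Le].

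**Notation.** We write $|\cdot|$ for the Hilbert–Schmidt norm, $\|\cdot\|$ for the operator norm, and $\operatorname{Im}X=(X-X^*)/2\mathrm i$. Implicit constants and small constants $c>0$ may depend on $P$, $\varepsilon$ and a moment order $p$. An event is *overwhelming* if its complement has probability $O(N^{-D})$ for every $D$.

## 2. Reduction to a regular edge

Let $I=\{\pm1,\dots,\pm r\}$ and $s_{-i}=s_i^{-1}$. A *pencil* is
$$H=a_0-\sum_{i\in I}a_is_i,\qquad a_0=a_0^*,\quad a_{-i}=a_i^*.$$

**Theorem 3.** Let $0<\varepsilon<1/10$. If $H$ is a pencil with $\lambda(H)\ge0$, then $\pi_N(H)\ge-CN^{-2/3+\varepsilon}$ with probability at least $1-N^{-c}$.

This implies Theorem 1 by the linearization trick [Pi]. The norm of $P$ is the top of the spectrum of its self-adjoint dilation. A self-adjoint $P$ of degree at most $2d$ equals $w^*Kw$, where $w$ is the column of words of length at most $d$ and $K$ is a Hermitian matrix. Since $w^*w$ is a scalar, $P+\text{const}=P_1^*P_1$ with $\deg P_1\le d$. Dilating $P_1$ and iterating reduces the degree to one. Each reduction multiplies the error by a constant.

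### The tree

View $\lambda(H)\ge0$ as an operator on the Cayley tree. For $z\notin[0,\infty)$, let $g(z)$ be the root block of its resolvent. Let $\gamma_i(z)$ be the root block of the resolvent on the branch of words beginning with $s_i$. Schur complements give
$$\Sigma_i:=a_i\gamma_ia_i^*,\qquad g^{-1}=a_0-z-\sum_j\Sigma_j,\qquad\gamma_i^{-1}=g^{-1}+\Sigma_{-i}.\tag{1}$$
Define $I\times I$ block matrices $V,T$ whose only nonzero blocks are
$$V_{ii}=\Sigma_i,\qquad V_{i,-i}=-a_i,\qquad T_{i,-i}=t_i:=a_i\gamma_ig^{-1}=g^{-1}\gamma_{-i}a_i.$$
Inverting $2\times2$ blocks gives the equality of the two formulas for $t_i$, and the *tree switching identity*
$$(g^{-1}+V)^{-1}=g+gTg,\qquad T(1+gV)=-V=(1+Vg)T.\tag{2}$$

Call $H$ *regular* if there are matrices $\gamma_i^0>0$ and $b_i$, with $\|b_i\|<1$, such that for small $\kappa>0$, $|w+\kappa|\le\kappa/2$ and $0<\eta\le\kappa/2$,
$$(g,\gamma_i,t_i)(w)=(1,\gamma_i^0,b_i)+O(\sqrt\kappa),\qquad\operatorname{Im}\gamma_i(-\kappa+\mathrm i\eta)\asymp\eta/\sqrt\kappa.\tag{3}$$
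The last comparison is in the order of Hermitian matrices.

**Proposition 4.** It suffices to prove Theorem 3 for regular pencils.

*Proof.* **Certificates.** A *certificate* consists of Hermitian matrices $Z\ge0$ and $\Sigma_i$ with $a_0=Z+\sum\Sigma_i$, such that for each $i>0$,
$$V_i+(Z\oplus0)\ge0,\qquad V_i+(0\oplus Z)\ge0,\qquad V_i:=\begin{pmatrix}\Sigma_i&-a_i\\-a_i^*&\Sigma_{-i}\end{pmatrix}.\tag{4}$$
A certificate implies $\lambda(H)\ge0$: assign the term $Z$ at each non-root vertex to the edge towards the root. Conversely, (1) at $z=-\kappa$ gives a bounded certificate for $H+\kappa$. Any limit point as $\kappa\to0$ certifies $H$.

A tuple of $2m\times2m$ matrices $C_i\ge0$, used as quadratic forms on the edges, defines a pencil $H_C$ that is nonnegative in every unitary representation. The tuples with $\lambda(H-H_C)\ge0$ form a compact set, since $\sum\operatorname{tr}C_i\le\operatorname{tr}a_0$. Choose one that maximizes $\sum\operatorname{tr}C_i$, and replace $H$ by $H-H_C$.

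Now, in every certificate, the two nonnegative matrices in (4) have ranges that meet only in $0$. Otherwise a positive rank-one matrix could be subtracted from $V_i$. So both matrices vanish on the kernel of their difference, which is $\ker Z\oplus\ker Z$. Thus $H$ is supported on $\operatorname{ran}Z$.

If $Z=0$ we are done. Otherwise, restrict to $\operatorname{ran}Z$ and apply a congruence to obtain a certificate $(1,\Sigma_i^0)$.

In any certificate with $Z>0$, both matrices in (4) have rank at least $m$, and hence exactly $m$. Therefore
$$\Sigma_i=a_i(Z+\Sigma_{-i})^{-1}a_i^*\quad\text{for every certificate with }Z>0.\tag{5}$$
Put $\gamma_i^0=(1+\Sigma^0_{-i})^{-1}$ and $b_i=a_i\gamma_i^0$. These solve (1) with $z=0$ and $g=1$. The matrix $1+V_i$ is positive definite, and by (2) its inverse is $\left(\begin{smallmatrix}1&b_i\\b_{-i}&1\end{smallmatrix}\right)$. Hence $b_{-i}=b_i^*$ and $\|b_i\|<1$.

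**A fixed point.** For Hermitian tuples $R=(R_i)$, define
$$\hat R_i=\sum_{j\ne i}R_j,\qquad(\mathcal SR)_i=b_i\hat R_{-i}b_i^*,\qquad[R,R']=\sum_i\operatorname{tr}\hat R_iR_i'.$$
The form is symmetric, and $[R,\mathcal SR']=[\mathcal SR,R']$. We need two facts about nonzero tuples $R\ge0$.

First, $\mathcal SR=\mu R$ forces $\mu=1$. To see this, take $\Sigma_i=\Sigma_i^0+tR_i$ and $Z=1-t\sum R_j$, with $t$ small. The left side of (5) minus the right side is at least $(t(1-\mu)-Ct^2)R_i$. If $\mu\ne1$, one sign of $t$ gives a certificate that violates (5).

Second, $\mathcal SR=R$ forces $[R,R]>0$. Otherwise the $R_i$ have orthogonal ranges. Then $\|R_i\|\le\|b_i\|^2\max_j\|R_j\|$ for all $i$, which is impossible.

Let $R^0\ge0$ be a fixed point of maximal total rank, possibly zero. The cone $\{R\ge0:[R^0,R]=0\}$ is $\mathcal S$-invariant. If it were nonzero, it would contain an eigenvector $R$, by the Perron–Frobenius theorem for cones. This $R$ would be fixed, so $R\le CR^0$ by maximality, and then $[R,R]=0$. This contradicts the second fact. So the cone is zero, which means that every $\hat R_i^0$ is positive definite.

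**The square root.** Suppose that matrices $\Gamma_i>0$ satisfy
$$\Gamma_i^{-1}\le a_0+\kappa-\sum_{j\ne-i}a_j\Gamma_ja_j^*\qquad(i\in I).$$
Then $\gamma_i(-\kappa)\le\Gamma_i$. Indeed, the quadratic form of $H+\kappa$ on the branch dominates $\Gamma_i^{-1}$ at the root plus the squares $|\Gamma_j^{1/2}a_j^*\psi_x-\Gamma_j^{-1/2}\psi_{xs_j}|^2$ over the outward edges.

In particular, $\delta_i:=\gamma_i^0-\gamma_i(-\kappa)\ge0$. Put $R_i=a_i\delta_ia_i^*$ and $K_i=\kappa+\hat R_{-i}$. These are bounded, and $\gamma_i(-\kappa)^{-1}=(\gamma_i^0)^{-1}+K_i$. It follows that
$$\delta_i\le\gamma_i^0(K_i-cK_i^2)\gamma_i^0,\qquad R_i\le(\mathcal SR)_i+\kappa b_ib_i^*-cb_iK_i^2b_i^*.$$
Pairing with $R^0$ gives $|b_iK_i|\lesssim\sqrt\kappa$. Since $0\le R_i\le b_iK_ib_i^*$, we obtain $R_i,K_i,\delta_i=O(\sqrt\kappa)$.

For small $c$, the matrices $\Gamma_i=((\gamma_i^0)^{-1}+c\sqrt\kappa\,\hat R^0_{-i})^{-1}$ also satisfy the comparison hypothesis. The terms of order $\sqrt\kappa$ cancel, and the remainder is $O(c^2\kappa)$. Thus $\delta_i\asymp\sqrt\kappa$.

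Each quadratic form of $\delta_i$ is concave in $\kappa$, so its derivative is comparable to $\kappa^{-1/2}$. In other words, the spectral measure $\mu_i$ of $\gamma_i$ satisfies $\int(x+\kappa)^{-2}d\mu_i(x)\asymp\kappa^{-1/2}$. Together with (1), this gives (3). ∎

## 3. The switching process

From now on $H$ is regular. Sections 3–6 treat permutations. Put
$$\kappa=N^{-2/3+\varepsilon},\qquad\eta_1=\kappa N^{-2\varepsilon/3},\qquad\eta_2=\kappa N^{-\varepsilon/2},\qquad z_j=-\kappa+\mathrm i\eta_j.$$
Until Section 6, fix $z=-\kappa+\mathrm i\eta\in\{z_1,z_2\}$, and set
$$y=\eta/\sqrt\kappa,\qquad W=\sqrt{N\eta y}\in\{N^{\varepsilon/12},N^{\varepsilon/4}\},\qquad A=N^{\varepsilon/1000},$$
$$k_0=\lceil N\kappa\rceil,\qquad k_1=\lceil W/y^2\rceil,\qquad\zeta=\zeta_k=\frac1{y\max(k,k_1)}.$$
Then $k_0<k_1<N$. We will constantly use that, for $k\ge k_0$,
$$W/k\lesssim\zeta\le y/W,\qquad k\zeta^2\le1/W,\qquad A^{80}\le W.\tag{6}$$

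We build the permutations $\sigma_i=\sigma_{-i}^{-1}$ edge by edge. Time $k$ runs down from $N$. At time $k$ the current graph is $\Gamma_k$, and $\sigma_i$ is undefined on a set $D_i$ of $k$ vertices. A *half-edge* of type $i$ is a pair $h=(i,x)$ with $x\in D_i$.

A step chooses independent uniform half-edges $h_i=(i,x_i)$, $i\in I$, and sets $\sigma_i(x_i)=x_{-i}$. The final permutations are independent and uniform. Given any $\Gamma_k$, its edges of each colour were added in uniformly random order. A prime on a quantity of the process denotes its value after the step, and $\mathbb E_k$ averages over the step.

Let $n=k-1$. Let $\mathcal B_i\subset\mathbf 1^\perp$ consist of the sum-zero functions supported on $D_i$, and let $\Pi_i$ be its projection. For $h=(i,x)$ put $e_h=\Pi_i\delta_x$, and put $u_i=\sqrt{k/n}\,e_{h_i}$. Then $\sum_{h\text{ of type }i}e_he_h^*=\Pi_i$, and
$$\mathbb E_ku_i=0,\qquad\mathbb E_ku_iu_i^*=\Pi_i/n,\qquad\Pi_i'=\Pi_i-u_iu_i^*,\qquad e_h'=e_h+e_{h_i}/n,\tag{7}$$
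where the last identity is for surviving $h$ of type $i$.

Let $S_i=\pi_N(s_i)$ act by $S_i\psi=\psi\circ\sigma_i$, so that $S_iu_{-i}=u_i$. On $\mathbb C^m\otimes\mathbf 1^\perp$ define
$$H_k=a_0-\sum_ia_i\otimes S_i(1-\Pi_{-i}),\qquad M_k=H_k-z-\sum_i\Sigma_i(z)\otimes\Pi_i,\qquad G=M_k^{-1}.$$
These depend only on $\Gamma_k$. The last term of $M_k$ attaches an infinite branch to each free direction. A step switches two such attachments into a finite edge and a detached tree.

Let $\mathcal E_i=\operatorname{ran}a_i$ and $\mathcal B=\bigoplus_i\mathcal E_i\otimes\mathcal B_i$. Let $J:\mathcal B\to\mathbb C^m\otimes\mathbf 1^\perp$ be the sum of the inclusions. We regard $e_h$ and $u_i$ as maps $\mathcal E_i\to\mathcal B$. Then $U=(u_i)_{i\in I}$ is an isometry $\bigoplus\mathcal E_i\to\mathcal B$, and we put $\Pi'=1-UU^*$.

On $\mathcal B$ and on $\bigoplus\mathcal E_i$, the letter $g$ denotes the block-diagonal operator of compressions of $g$. The matrices $V,T$ are supported on $\bigoplus\mathcal E_i$, so the last two identities in (2) persist. Define
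$$\hat G=J^*GJ,\qquad X=\hat G-g,\qquad X_{hh'}=e_h^*Xe_{h'},\qquad X_U=U^*XU.$$

We have $M_{k-1}=M_k+JUVU^*J^*$. By (2),
$$1+(g+X_U)V=(1-X_UT)(1+gV).\tag{8}$$
Since $\Pi'gU=0$, the resolvent identity gives the exact recursion
$$X'=\Pi'(X+XU\mathcal TU^*X)\Pi',\qquad\mathcal T=T(1-X_UT)^{-1}.\tag{9}$$

### Ward inequalities

Let $P_i=\operatorname{Im}\Sigma_i$ and $\mathbf P=\bigoplus P_i\otimes\Pi_i$. By (3), $\mathbf P\asymp y$ on $\mathcal B$. Since $-\operatorname{Im}M_k=\eta+J\mathbf PJ^*$,
$$\hat G\mathbf P\hat G^*\le\operatorname{Im}\hat G,\quad\hat G^*\mathbf P\hat G\le\operatorname{Im}\hat G,\quad\|\hat G\|\lesssim1/y,\quad\eta|J^*G|^2\le\operatorname{tr}\operatorname{Im}\hat G.\tag{10}$$
Let $Y_i$ and $\tilde Y_i$ be the compressions to $\mathcal E_i$ of
$$\operatorname{Im}g-gP_ig^*=g(-\operatorname{Im}\gamma_{-i}^{-1})g^*\quad\text{and}\quad\operatorname{Im}g-g^*P_ig=g^*(-\operatorname{Im}\gamma_{-i}^{-1})g.$$
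The two formulas for $t_i$ and (3) give
$$Y_i\asymp\tilde Y_i\asymp y,\qquad t_iY_{-i}t_i^*=P_i=t_{-i}^*\tilde Y_{-i}t_{-i},\qquad|\operatorname{Im}g(z)|+|\operatorname{Im}T|\lesssim y.\tag{11}$$

## 4. Admissible states

Fix $q\in(1/2,1)$ with $q>\max\|b_i\|$. Put
$$\ell=\Big\lfloor\frac{\log A}{100r\log(2r)}\Big\rfloor,\qquad\delta=q^{\ell/2},\qquad n_0=\lfloor\log\log N\rfloor.$$
Thus $A^{-1}\le q^\ell\le N^{-c}$. Let $\varphi=\varphi_k$ equal $1$ if $k>Ne^{-\sqrt{\log N}}$, and $q^{n_0}$ otherwise. Then
$$\varphi\ge1/\log N,\qquad\sum_{k\le N}\sqrt{\varphi_k}/k=o(\log N).$$

A *walk* from $h$ to $h'$ is a non-backtracking walk in $\Gamma_k$ between their vertices. We allow length zero only when $h\ne h'$. A walk with labels $i_1,\dots,i_d$ has weight $gt_{i_1}g\cdots t_{i_d}g$, compressed to the spaces $\mathcal E_i$ at its two ends. This weight is $O(q^d)$.

Let $L_{hh'}$ be the total weight of the walks of length at most $\ell$, and put $E_{hh'}=X_{hh'}-L_{hh'}$. Call $h$ *isolated* if no walk of length at most $n_0$ joins it to any half-edge. Consider three conditions.

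- **(C1)** Every ball of radius $10r\ell$ contains at most one cycle.
- **(C2)** At most $A$ vertices are the base of a closed non-backtracking walk with length in $[1,\ell]$.
- **(C3)** If $k\le Ne^{-\sqrt{\log N}}$, at most $ke^{-\sqrt{\log N}/2}$ half-edges are not isolated.

These hold for all $k\ge k_0$ with probability at least $1-N^{-c}$. For (C1) and (C2), it suffices to consider $\Gamma_0$. Exploring a ball takes $O(A^{1/10})$ exposures, and each closes a cycle with probability $O(A^{1/10}/N)$. A union bound gives (C1), and Markov's inequality gives (C2).

For (C3), condition on $\Gamma_0$ and expose the $rk$ missing edges one at a time. Each is within distance $n_0$ of an earlier one with conditional probability at most $(\log N)^Ck/N$. By Chernoff's bound and (C2), it is overwhelming that at most $(\log N)^{C'}(1+k^2/N)+2rA$ half-edges are not isolated.

Let $\operatorname{tr}_i$ be the partial trace over $\mathcal B_i$ of the $i$th diagonal block. Define
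$$Q_i=\frac{\operatorname{tr}_iX}n,\qquad F=\frac{|X|^2}{k^2},\qquad v=\frac1k\sum_h|X_{hh}|^2,\qquad\theta_h=\frac{|e_h^*X|^2+|Xe_h|^2}k,$$
and write $Q=(Q_i)$ and $\theta=\max_h\theta_h$. A state is *admissible* if (C1)–(C3) hold and
$$\max|E_{hh'}|\le\delta,\quad\theta\le A\zeta,\quad v\le A^2\zeta,\quad|Q|\le A^3\zeta,\quad\text{and }F\le A^4\zeta^2\text{ if }k\le k_1.\tag{12}$$

**Proposition 5.** With probability at least $1-N^{-c}$, every state with $k\ge k_0$ is admissible.

### Consequences of admissibility

Suppose the state is admissible. In a connected graph with at most one cycle, two vertices are joined by at most two non-backtracking walks of each length. Hence $|L_{hh'}|\lesssim q^d$, where $d$ is the length of a shortest walk. In particular, all entries of $X$ are bounded.

Insert $\hat G=g+X$ in (10), take partial traces, and use $|Q|\le A^3y/W$. This gives
$$\frac{\operatorname{tr}_i(X\mathbf PX^*)}n\le\Big(1+\frac{CA^3}W\Big)Y_i,\qquad\frac{\operatorname{tr}_i(X^*\mathbf PX)}n\le\Big(1+\frac{CA^3}W\Big)\tilde Y_i.\tag{13}$$
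Thus $F\lesssim1/k$ and $\sum_h\theta_h\lesssim1$. Also $\|X\|\lesssim A^2k\zeta$, by (10) if $k>k_1$ and by (12) otherwise.

Take $p$ so large that $2rq^{p-1}\le1$ and $\delta^p\le N^{-2}$. Let $\chi(h)$ be the sum of the $p$th powers of the norms of all entries of $X$ and $L$ in row and column $h$. Then $\chi(h)\lesssim1$ always, and $\chi(h)\lesssim q^{n_0}$ for isolated $h$. By (C3),
$$\chi\lesssim1,\qquad\mathbb E_k\chi(h_i)\lesssim\varphi,\qquad\frac1k\sum_{h,h'}|X_{hh'}|^4\lesssim\varphi.\tag{14}$$
For the last bound when $\varphi<1$, count the pairs joined by a walk of length at most $n_0$ using (C3). All other entries are $O(q^{n_0})$, and $kF\lesssim1$.

Call a step *good* if $\Gamma_{k-1}$ satisfies (C1). Write $L_U=(L_{h_ih_j})$ and $L_{hU}=(L_{hh_i})_i$, and use similar notation for columns and for $E$. Then $X_U=L_U+E_U+O(1/k)$.

A walk in $\Gamma_{k-1}$ splits uniquely at its passages through the new edges. Consider walks that use a new edge and whose pieces have length at most $\ell$. They stay within distance $\ell$ of the $x_i$. On a good step, each component of this region has at most one cycle. So those of length greater than $j$, with given ends, have total absolute weight $O(q^j)$.

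Consequently $\|(L_UT)^j\|\lesssim q^j$. For surviving $h,h'$ we also get
$$L'_{hh'}=L_{hh'}+L_{hU}\mathcal T^LL_{Uh'}+O(q^\ell),\qquad\mathcal T^L=T(1-L_UT)^{-1}.\tag{15}$$
Since $X_U-L_U=O(\delta)$, there are constants $q_1<1$ and $C_0$ such that
$$\|(X_UT)^j\|\lesssim q_1^j\quad\text{and}\quad\|\mathcal T\|\le C_0\qquad\text{on good steps}.\tag{16}$$

To average over all steps, define
$$\tilde{\mathcal T}=T+TX_UT+1_{\rm good}\,TX_U\mathcal TX_UT,\qquad\Xi=U\tilde{\mathcal T}U^*,\qquad\Delta=X\Xi X.$$
The matrix $\tilde{\mathcal T}$ is bounded, and it equals $\mathcal T$ on good steps. Let $\omega_i$ be the sum of the norms of the blocks in row and column $i$ of $X_U$. Then
$$|\tilde{\mathcal T}_{ij}-T_{ij}|\lesssim\min(\omega_{-i},\omega_{-j}),\qquad\mathbb E_k[\omega_{-i}^2\mid h_i]\lesssim v+\theta.\tag{17}$$

**Lemma 6.** Let $\mathbf Q=\bigoplus_it_iQ_{-i}t_{-i}\otimes\Pi_i$. In an admissible state,
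$$\|\mathbb E_k\Xi-\mathbf Q/n\|\lesssim A^2\zeta/k,\qquad\|\mathbb E_k\Xi\|\lesssim A^3\zeta/k.\tag{18}$$
For any operator $R$ determined by the state,
$$\mathbb E_k|R\Xi X|^2\lesssim|R|^2\big(F+\theta(v+\theta)\big).\tag{19}$$

*Proof.* The term $UTU^*$ has mean zero. In
$$UTX_UTU^*=\sum_{i,j}u_it_i(u_{-i}^*Xu_{-j})t_{-j}u_j^*,$$
only the terms $j=\pm i$ have nonzero mean. The terms $j=i$ give $\mathbf Q/n$. The terms $j=-i$ give $n^{-2}$ times partial transposes of blocks of $X$, multiplied by bounded matrices. Their norm is $O(\|X\|/k^2)$.

Tested against unit vectors $w,w'$, the last term of $\Xi$ is at most $C\sum_{i,j}|u_i^*w|\,\omega_{-i}\,|u_j^*w'|\,\omega_{-j}$. By Cauchy–Schwarz and (17), its mean is $O((v+\theta)/k)$. This proves (18).

For (19), expand into the terms $Ru_i\tilde{\mathcal T}_{ij}u_j^*X$. Use independence when $i\ne j$. When $i=j$, use (17) and $|u_i^*X|^2\lesssim k\theta$. ∎

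Finally, let $\xi_h=|e_h^*XU|+|U^*Xe_h|$, so that $\xi_h\lesssim1$ and $\mathbb E_k\xi_h^2\lesssim\theta_h$. By (7) and (9), on a good step and for surviving $h,h'$,
$$X'_{hh'}=X_{hh'}+\Delta_{hh'}+R_{hh'},\qquad|R_{hh'}|\lesssim(\xi_h+\xi_{h'})/k+k^{-2}.\tag{20}$$
We set $R_{hh'}=0$ in all other cases.

### A moment lemma

**Lemma 7.** Let $(Z_j)$ be at most $N^3$ adapted processes in Hilbert spaces. Let $B=B_k>0$ be deterministic and nondecreasing as $k$ decreases, with $|Z_j|\le B$ initially. Suppose that before a stopping time $\tau$,
$$Z_j'=1_{\mathcal A_j}\,c_k\,\mathsf P_j(Z_j+d_j).$$
Here $\mathcal A_j$ is an event, $\mathsf P_j$ is a random orthogonal projection, and $1\le c_k=1+O(1/k)$ is deterministic. Put $\rho_j=|Z_j-\mathsf P_jZ_j|$ and $\hat Z_j=|Z_j|+B$. Assume:

- **(a)** $|\mathbb E_kd_j|\lesssim\varphi\hat Z_j/k$ and $\mathbb E_k|d_j|^2\lesssim\varphi\hat Z_j^2/k$.
- **(b)** $\rho_j^2\lesssim\varphi\hat Z_j^2$ and $\mathbb E_k\rho_j^2=(1-c_k^{-2})|Z_j|^2+O(\varphi\hat Z_j^2/k)$.
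- **(c)** For every large fixed $p$, $\ \sum_j\mathbb E_k1_{\mathcal A_j}|d_j|^p\lesssim\frac\varphi k\sum_j|Z_j|^p+N^3B^p$.

Then for every $c>0$, it is overwhelming that $|Z_j|\le N^cB_k$ for all $j$ and all times up to and including $\tau$. If $|d_j|\lesssim B$, then (c) follows from (a).

*Proof.* For $p\ge4$ and large $C_p$,
$$|x+d|^p\le\Big(|x|^p+p|x|^{p-2}\operatorname{Re}\langle x,d\rangle+C_p|x|^{p-2}|d|^2\Big)+C_p|d|^p,$$
and the bracket is nonnegative. Apply this with $x=\mathsf P_jZ_j$, and drop $1_{\mathcal A_j}$ from the bracket.

By (b), Taylor's formula and Bernoulli's inequality,
$$c_k^p\,\mathbb E_k|x|^p\le|Z_j|^p+O(\varphi\hat Z_j^p/k).$$
The mean of the linear term is at most
$$C\hat Z_j^{p-1}|\mathbb E_kd_j|+C\hat Z_j^{p-2}\,\mathbb E_k[\rho_j|d_j|]\lesssim\sqrt\varphi\,\hat Z_j^p/k.$$
The other two terms are controlled by (a) and (c). So $\Psi=\sum|Z_j|^p$ satisfies
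$$\mathbb E_k\Psi'\le(1+C\sqrt\varphi/k)\Psi+CN^3B^p.$$
The product of the factors $1+C\sqrt{\varphi_k}/k$ is $N^{o(1)}$. Hence the stopped process has mean at most $N^5B_k^p$ at time $k$. Apply Markov's inequality with large $p$. ∎

## 5. Proof of Proposition 5

Let $\tau$ be the first inadmissible time, or $k_0$ if there is none. We show that (12) holds up to and including $\tau$, outside an event of probability $N^{-c}$. That event includes the failure of (C1)–(C3) at some time, so outside it every step is good. We never condition on it.

Initially $E_{hh'}=O(1/N)$, $v=0$ and $Q=0$.

**Step 1: the entries.** Apply Lemma 7 to $Z_{hh'}=E_{hh'}$, with $B=q^\ell$, $\mathsf P=1$ and $c_k=1$. The event $\mathcal A$ is that the step is good and $h,h'$ survive. The increment is
$$d=\Delta_{hh'}+R_{hh'}-1_{\mathcal A}(L'_{hh'}-L_{hh'}).$$

The last term is bounded. If it is nonzero, some $h_i$ is within distance $\ell$ of $h$. Moreover, $h_{-i}$ is then joined by a walk of length at most $\ell$ to $h'$, to another $h_j$, or to itself. By (C2), this has probability $O(A^2/k^2)$. Using (17), (18) and (20),
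$$|\mathbb E_kd|\lesssim A^4\zeta^2+\sqrt\theta/k+A^2/k^2,\qquad\mathbb E_k|d|^2\lesssim\theta(v+\theta)+A^2/k^2.$$
Both are $O(W^{-1/4}/k)$, which proves (a).

For (c), put $\alpha_h=L_{hU}\mathcal T^L$ and $\beta_{h'}=\mathcal TU^*Xe_{h'}$. Since $\mathcal T-\mathcal T^L=\mathcal T^L(X_U-L_U)\mathcal T$, equation (15) gives, on $\mathcal A$,
$$d=E_{hU}\beta_{h'}+\alpha_hE_U\beta_{h'}+\alpha_hE_{Uh'}+O(q^\ell).$$
By the first bound in (17) and its analogue for $\mathcal T^L$, the $i$th blocks satisfy
$$\sum_h\big(|\alpha_h(i)|^p+|\beta_h(i)|^p\big)\lesssim\chi(h_{-i}).$$
Since $\chi\lesssim1$, it follows that
$$\sum_{h,h'}1_{\mathcal A}|d|^p\lesssim\sum_i\chi(h_{-i})\sum_h\big(|E_{hh_i}|^p+|E_{h_ih}|^p\big)+N^2B^p.$$
The half-edges $h_i$ and $h_{-i}$ are independent, so (14) gives (c).

The lemma yields $\max|E_{hh'}|\le\delta$. With bounded entries, (10) gives $\theta\lesssim1/(ky)$. Thus
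$$\theta\lesssim\zeta\qquad\text{for }k\ge k_1.\tag{21}$$

**Step 2: the diagonal.** Take $Z=(X_{hh})_h/\sqrt k$ and $d=(\Delta_{hh}+R_{hh})_h/\sqrt k$. Let $\mathcal A$ be the event that the step is good, and let $\mathsf P$ delete the chosen half-edges. Put $c_k^2=k/(k-1)$ and $B^2=A^{3/2}\zeta$.

We have $\rho^2\lesssim1/k$ and $\mathbb E_k\rho^2=v/k$, so (b) holds. By (18) and $\sum\theta_h^2\lesssim\theta$,
$$|\mathbb E_kd|\lesssim A^3\zeta\sqrt{\theta/k}+k^{-3/2}.$$
In $\sum_h\mathbb E_k|\Delta_{hh}|^2$, the off-diagonal blocks of $\tilde{\mathcal T}$ contribute $O(\sum\theta_h^2)$. The diagonal blocks contribute $O(\varphi(v+\theta))$, by (14) and (17). Therefore
$$\mathbb E_k|d|^2\lesssim(\theta+\varphi v)/k+k^{-3},$$
and (a) follows from (6). Finally, $|d|^2\lesssim k^{-1}\sum\xi_h^2+k^{-4}\lesssim B^2$. The lemma gives $v\le A^2\zeta$.

**Step 3: the trace.** On good steps,
$$(n-1)(Q_i'-Q_i)=Q_i-u_i^*Xu_i+\operatorname{tr}_i\Delta-u_i^*\Delta u_i.\tag{22}$$
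Use (22) to define an increment on all steps. This increment is $O(\theta+1/k)$.

To bound its second moment, note that for $j\ne l$ and any bounded deterministic $K$,
$$\mathbb E_k|u_l^*XKXu_j|^2\lesssim\|X\|^2F\lesssim A^4k\zeta^2.$$
This controls the contribution of the off-diagonal blocks of $\tilde{\mathcal T}$ to $\mathbb E_k|\operatorname{tr}_i\Delta|^2$. By (17), the diagonal blocks contribute $O(kF\cdot k\theta(v+\theta))$. The other terms of (22) have second moment $O(v+\theta)$.

So the increment has second moment $O(A^4\zeta^2/k)$. Lemma 7, with $B=A^{9/4}\zeta$, bounds the martingale part of $Q$ by $A^{7/3}\zeta$.

By (18), the drift of $Q_i$ is
$$\frac{\operatorname{tr}_i(X\mathbf QX)}{n(n-1)}+O(A^2\zeta/k).\tag{23}$$
We need a sharp constant for the first term. Use the norm
$$\|Q\|_*=y\max_i\|Y_i^{-1/2}Q_i\tilde Y_i^{-1/2}\|\asymp|Q|.$$
By (11), $\|\mathbf P^{-1/2}\mathbf Q\mathbf P^{-1/2}\|\le\|Q\|_*/y$. By Cauchy–Schwarz and (13), the first term of (23) has $*$-norm at most $\nu_k\|Q\|_*$, where $\nu_k=(1+W^{-1/2})/k$. For $k\le k_1$ it is also $O(F|Q|)$, so there we may take $\nu_k=W^{-1/2}/k$. Hence
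$$\|Q(k)\|_*\le A^{5/2}\zeta_k+\sum_{j>k}\nu_j\|Q(j)\|_*.$$
Since $\prod_{k<l<j}(1+\nu_l)\lesssim\zeta_k/\zeta_j$, Gronwall's inequality gives $|Q|\lesssim A^{5/2}\zeta\log N$. Thus $|Q|\le A^3\zeta$.

It remains to bound $\theta$ and $F$ for $k\le k_1$.

**Step 4: rows after time $k_1$.** For $h$ of type $i$, take
$$Z_h=e_h^*X/\sqrt n,\qquad d_h=n^{-1/2}\big(e_h^*\Delta+n^{-1}e_{h_i}^*(X+\Delta)\big).$$
Let $\mathcal A$ be the event that the step is good and $h$ survives. Let $\mathsf P$ be right multiplication by $\Pi'$, and put $c_k^2=n/(n-1)$ and $B=C\sqrt\zeta$. The initial bound is (21).

Condition (b) holds because $\rho_h^2\lesssim1/k$ and $\mathbb E_k\rho_h^2=|Z_h|^2/n$. The second part of $d_h$ is $O(k^{-3/2}|U^*X|)$, and $\mathbb E_k|U^*X|^2\lesssim1$. So Lemma 6 gives
$$|\mathbb E_kd_h|\lesssim A^5\zeta^2|Z_h|+k^{-3/2},\qquad\mathbb E_k|d_h|^2\lesssim A^4\zeta^2|Z_h|^2+k^{-3},$$
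which is (a). By (17) and $\omega_{-j}^p\lesssim\chi(h_{-j})$,
$$\sum_h|d_h|^p\lesssim\sum_{i\ne j}\chi(h_i)|Z_{h_j}|^p+NB^p.$$
This gives (c), by (14). Columns are treated identically. Hence $\theta\le A\zeta$.

**Step 5: $F$ at time $k_1$.** Let $k=k_1$. Let $\Omega$ be the event that (C1)–(C3), (21) and the first four bounds of (12) hold. We claim that
$$\mathbb E[1_\Omega F]\lesssim A^2\zeta^2.\tag{24}$$

Perform two further steps, choosing half-edges $h_i$ and then $\bar h_i$. Double primes denote the result. Let $\bar U=(U^{(1)},U^{(2)})$ collect the two isometries, and put $\bar V=V\oplus V$ and $X_{\bar U}=\bar U^*X\bar U$. Let $f=(e_{h_i}-e_{\bar h_i})_{i\in I}$.

By (7), $f=\bar Uw$, where the two blocks of $w$ are bounded scalars. We also have
$$\mathbb E_k|Xf|^2=2|X|^2/n,\qquad\mathbb E_k|X_{\bar U}|^2\lesssim v+F.$$
Put $K=\Pi''X\bar U$ and $K^\circ=J''^*G''J\bar U$. The resolvent identity gives
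$$K=K^\circ(1+\bar Vg+\bar VX_{\bar U}).$$
The matrix $1+\bar Vg$ has a bounded inverse, and $(1+\bar Vg)w=w(1+Vg)$. If $|X_{\bar U}|$ is below a small constant, then $|K^\circ|\lesssim|K|$, and so
$$|Kw|\lesssim|K^\circ w|+|K|\,|X_{\bar U}|.$$
Otherwise this inequality is trivial. Since $|K|^2\lesssim k\theta$,
$$|Xf|^2\lesssim|K^\circ w|^2+(1+k\theta)|X_{\bar U}|^2.\tag{25}$$

The operator $\hat G''-\Pi''\hat G\Pi''$ has bounded rank and norm $O(1/y)$. So $\Omega$ is contained in the event $\Omega''=\{\operatorname{tr}\operatorname{Im}\hat G''\le Cky\}$, which depends only on $\Gamma_{k-2}$.

The columns of $Jf$ are differences of two point masses. Given $\Gamma_{k-2}$, each of these points is uniform on $N-k+2$ vertices. By (10),
$$\mathbb E[1_{\Omega''}|K^\circ w|^2]\lesssim\frac1N\mathbb E[1_{\Omega''}|J''^*G''|^2]\lesssim\frac{ky}{N\eta}\asymp k\zeta^2.$$
Averaging (25) over $\Omega$ proves (24). Thus $F\le A^3\zeta^2$ on $\Omega$, outside an event of probability $O(1/A)$.

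**Step 6: $F$ after time $k_1$.** Take $Z=X/n$, $d=\Delta/n$, $\mathsf PZ=\Pi'Z\Pi'$, $c_k=n/(n-1)$ and $B=2A^{3/2}\zeta$. Let $\mathcal A$ be the event that the step is good. Then
$$\rho^2=\frac{|XU|^2+|U^*X|^2-|X_U|^2}{n^2}\lesssim\frac\theta k,\qquad\mathbb E_k\rho^2=\frac2n|Z|^2+O\Big(\frac{v+F}{k^2}\Big).$$
By (6), this gives (b). Lemma 6 gives $|\mathbb E_kd|\lesssim A^5\zeta^2|Z|$ and $\mathbb E_k|d|^2\lesssim A^4\zeta^2|Z|^2$, which is (a). Finally, $|d|\lesssim\theta\le B$. Lemma 7 yields $F\le A^4\zeta^2$.

The state at $\tau$ is therefore admissible, which proves Proposition 5. ∎

## 6. Excluding outliers

For a scalar or matrix function $f$, define
$$\mathfrak df=\operatorname{Im}f(z_1)-\frac{\eta_1}{\eta_2}\operatorname{Im}f(z_2).$$
In this section $y$ and $W$ refer to $z_1$. Suppose that $f$ is analytic on $|w+\kappa|\le\kappa/2$, Hermitian on the real axis, and equal to a constant plus $O(\sqrt\kappa)$. Taylor's formula and Cauchy's estimate give
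$$|\mathfrak df|\lesssim\eta_1\eta_2^2\sup_{|w+\kappa|\le\eta_2}|f'''(w)|\lesssim yN^{-\varepsilon}.\tag{26}$$

For $\operatorname{Im}z>0$, the spectrum of $M_k(z)$ lies in the lower half-plane. Put $\Phi_k(z)=\operatorname{tr}\log M_k(z)$, using the principal branch.

**Proposition 8.** With probability at least $1-N^{-c}$, we have $|\mathfrak d\Phi_{k_0}|\le N^{-c}$.

*Proof.* **The increments.** Put $\psi_0=\operatorname{tr}\log g^{-1}$ and $\psi_1=\operatorname{tr}\log(g^{-1}+V)-2r\psi_0$, using the uncompressed matrices. On a good step from an admissible state, we claim that
$$\Phi_{k-1}-\Phi_k=\psi_1+\Lambda,\qquad\Lambda=-\sum_{j\ge1}\frac1j\operatorname{tr}(X_UT)^j.\tag{27}$$
By (8), only the branch of the logarithm needs checking. Let $\hat G_s=g+sX_U$. We show that $\det(1+t\hat G_sV)\ne0$ for all $(s,t)\in[0,1]^2$.

For $s=1$, this holds because $(1-t)M_k+tM_{k-1}$ has negative definite imaginary part. For $s<1$, equations (10), (11) and concavity give $\operatorname{Im}\hat G_s>\hat G_s(\operatorname{Im}V)\hat G_s^*$. A left null vector $w$ of $1+t\hat G_sV$ would satisfy $w^*(\operatorname{Im}\hat G_s)w=t\,w^*\hat G_s(\operatorname{Im}V)\hat G_s^*w$, which is impossible. Continuing the logarithm around the square proves (27).

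Summing over the steps,
$$\Phi_{k_0}=N(\psi_0+\psi_1)-\psi_0-k_0\psi_1+\sum_{k>k_0}\Lambda.\tag{28}$$
By (1) and (2), $\psi_1'=\sum\operatorname{tr}g\Sigma_i'$, and therefore $(\psi_0+\psi_1)'=-\operatorname{tr}g$. Hence the third derivative of $\psi_0+\psi_1$ is $O(\kappa^{-3/2})$. By (26), applying $\mathfrak d$ to the deterministic terms of (28) gives
$$O(N\kappa yN^{-\varepsilon})=O(N^{-\varepsilon/6}).$$

**A gain for $\operatorname{Im}X$.** Suppose the state is admissible for both $z_1$ and $z_2$. The function $\hat G$ is a matrix Herglotz function, so $\eta^{-1}\operatorname{Im}\hat G(-\kappa+\mathrm i\eta)$ decreases in $\eta$. Thus
$$0\le\mathfrak d\hat G\le\operatorname{Im}\hat G(z_1)\lesssim1/y.$$
By (26) and the bounds on $Q$, we have $\operatorname{tr}\mathfrak d\hat G\lesssim ky(N^{-\varepsilon}+A^3/W)$. It follows that $|\mathfrak d\hat G|^2\lesssim N^{-c}k$. Also $|\hat G(z_2)|^2\lesssim k$, since $F\lesssim1/k$. Therefore
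$$|\operatorname{Im}X(z_1)|^2\lesssim N^{-c}k.\tag{29}$$

**The random terms.** Split $X_U=D+O$ into its block-diagonal and off-diagonal parts. Put $K=X_UT$, $\beta_0=\sum_i|D_i||D_{-i}|$ and $\beta=|O|+\beta_0$. At both spectral parameters,
$$|K^2|\lesssim\beta,\qquad\mathbb E_k\beta_0^2\lesssim v^2\lesssim N^{-c}/k,\qquad\mathbb E_k\beta^2\lesssim1/k.$$
Write $\Lambda=\Lambda_1+\Lambda_2$, where $\Lambda_1=-\operatorname{tr}OT-\frac12\operatorname{tr}(DT)^2$ is defined on all steps. We have $|\Lambda_1|\lesssim\beta$. By independence, $|\mathbb E_k\Lambda_1|\lesssim|Q|^2\lesssim N^{-c}/k$.

Set $\Lambda_2=0$ on steps that are not good. On good steps,
$$\Lambda_2=-\tfrac12\operatorname{tr}(OT)^2-\sum_{j\ge3}\frac{\operatorname{tr}K^j}j.$$
In $\operatorname{tr}K^3$, the term with no factor $O$ vanishes, and the terms with one such factor are at most $C|O|\beta_0$. For $j\ge4$, use $K^j=K^2K^2K^{j-4}$ and (16). This gives $|\Lambda_2|\lesssim\beta^2$.

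Stop the process when admissibility first fails for $z_1$ or $z_2$. Orthogonality of martingale increments gives
$$\mathbb E\Big|\sum\Lambda(z_2)\Big|\lesssim\log N.\tag{30}$$

At $z_1$ we need a better bound on the imaginary part. Reversal of walks and (11) give $|\operatorname{Im}L_U|\lesssim y$, so $|\operatorname{Im}X_U|\lesssim\delta$. Put
$$\tilde K=X_U^*T^*,\qquad\beta_1=|\operatorname{Im}O|+\delta|O|+\beta_0.$$
Then $\operatorname{tr}\tilde K^j=\overline{\operatorname{tr}K^j}$, and
$$\|\tilde K^j\|\lesssim q_1^j,\qquad|\tilde K^2|\lesssim\beta,\qquad|K-\tilde K|\lesssim\delta,\qquad|K^2-\tilde K^2|\lesssim\beta_1.$$
Telescoping gives $|K^j-\tilde K^j|\lesssim jq_1^j\beta\beta_1$ for $j\ge4$. The terms of degree two or three with at least two factors $O$ have imaginary part at most $C|O|\beta_1$. Therefore
$$|\operatorname{Im}\Lambda_1|\lesssim\beta_1,\qquad|\operatorname{Im}\Lambda_2|\lesssim\beta\beta_1.$$
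By (29), $\mathbb E_k\beta_1^2\lesssim N^{-c}/k$. The same martingale estimate now gives
$$\mathbb E\Big|\sum\operatorname{Im}\Lambda(z_1)\Big|\lesssim N^{-c}.\tag{31}$$
Since $\eta_1/\eta_2=N^{-\varepsilon/6}$, the proposition follows from (28), (30), (31), Proposition 5 and Markov's inequality. ∎

**Proof of Theorem 3 for permutations.** Suppose that $H_{k_0}$ has an eigenvalue below $-\kappa$. For $x<0$ we have $\Sigma_i(x)\ge0$. So $M_{k_0}(x)$ has a negative eigenvalue for every $x\in(-\kappa,0)$.

The function $-\operatorname{Im}\Phi_{k_0}$ is bounded, nonnegative and harmonic in the upper half-plane. Its boundary values are then at least $\pi$ on $(-\kappa,0)$. The kernel in the next display is nonnegative on all of $\mathbb R$, so Poisson's formula gives
$$-\mathfrak d\Phi_{k_0}\ge\int_0^\kappa\Big(\frac{\eta_1}{x^2+\eta_1^2}-\frac{\eta_1}{x^2+\eta_2^2}\Big)dx\ge1.$$
By Proposition 8, we conclude that $H_{k_0}\ge-\kappa$ with probability at least $1-N^{-c}$.

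It remains to add the last edges. Condition on the final permutations, and let $\psi$ be a unit bottom eigenvector of $\pi_N(H)$. At time $k_0$, since $S_i\Pi_{-i}=\Pi_iS_i$,
$$|\langle\psi,(H_{k_0}-\pi_N(H))\psi\rangle|\lesssim\sum_i|\Pi_i\psi|^2.\tag{32}$$
Each $D_i$ is a uniform $k_0$-subset, so the right side has conditional mean $O(\kappa)$. If $\pi_N(H)$ has an eigenvalue below $-C\kappa$, with $C$ large, then $H_{k_0}$ has one below $-\kappa$ with conditional probability at least $1/2$. The former event thus has probability at most $2N^{-c}$. ∎

## 7. Haar matrices

Start with $\mathcal B_i=\mathbf 1^\perp$. Before each step, identify each $\mathcal B_i$ with the sum-zero functions on $k$ points by a fresh Haar orthogonal or unitary map. Include these maps in the state. They define the frame $(e_h)$, and the step proceeds as before.

Averaged over the fresh frame, the $u_i$ are independent and uniform on the unit spheres of the $\mathcal B_i$. Hence the matrices $S_i=\sum_{\rm steps}u_iu_{-i}^*$, $i>0$, are independent and Haar distributed. The operator identities of Section 3 are unchanged, and $X$, $Q$, $F$ and $\Phi_k$ do not depend on the frame.

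Define admissibility by (12) with $L=0$, omit (C1)–(C3), and call every step good. Then (16) holds because $|X_U|\lesssim\delta$. Equations (13) and (17), Lemma 6, Steps 3 and 6, and the proof of Proposition 8 apply unchanged. Three parts need replacing.

**Steps 1, 2 and 4.** Let $u,u'$ be independent uniform unit vectors in dimension $n\ge N^{1/3}$, and let $R$ be a fixed matrix. By the Hanson–Wright inequality for normalized Gaussian vectors, it is overwhelming that
$$\Big|u^*Ru-\frac{\operatorname{tr}R}n\Big|+|u^*Ru'|\le\frac{\log^3N}n|R|,\qquad|Ru|^2\le\frac{\log^3N}n|R|^2.$$
The bound $|Q|\le A^3\zeta$ alone implies (13), and hence $F\lesssim1/k$. Using polarization for pairs of the same type, we get in the fresh frame
$$\max|X_{hh'}|\lesssim A^3\zeta+k^{-1/2}\log^3N,\qquad\theta\lesssim k^{-1}\log^3N.$$
By (6), the first three bounds of (12) follow.

**Step 5.** One step suffices. The resolvent identity gives
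$$|XU|^2\lesssim|J'^*G'JU|^2+|X_U|^2.$$
Condition on the operators $S_j(1-\Pi_{-j}')$, $j\in I$. The vectors chosen so far of types $i$ and $-i$ can be rotated simultaneously without changing these operators. So $u_i$ is conditionally uniform on the unit sphere of $\mathbf 1^\perp\ominus\mathcal B_i'$, which has dimension $N-k+1$. The averaging at the end of Step 5 then gives (24).

**The last edges.** By the same invariance, given the final matrices, each $\mathcal B_i$ is a uniform subspace of dimension $k_0-1$. So the right side of (32) again has conditional mean $O(\kappa)$.

This proves Theorem 3, and hence Theorem 1, in all three models. ∎
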